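# Asymptotically uniform designs with any number of factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A uniform design minimizes a discrepancy among balanced designs with $N$ runs, $n$ factors and $s$ levels. We find the minimum to first order for every fixed $n\ge2$ as $s\to\infty$, uniformly in $N$. For the centered $L_2$-discrepancy it is
$$\frac{n(13/12)^{n-1}}{12s^2}+c_n\frac{(\log N)^{n-1}}{N^2},$$
where $c_n$ is the least energy of a point process that is invariant under translations and volume-preserving rescalings of the axes. The same constant governs the wrap-around, mixture, star, extreme and periodic $L_2$-discrepancies, also for unrestricted point sets. Thus Roth's theorem has an exact asymptotic constant in every dimension. Designs that are uniform under the centered discrepancy are asymptotically uniform under all the others. Good lattice point designs miss the minimum by a factor of at least $n+1$.

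## 1. Introduction

Uniform designs are a standard choice for experiments with quantitative factors; see Fang and Wang (1994) and Fang et al. (2000). They are defined by minimizing a discrepancy, most often the centered $L_2$-discrepancy (CD) of Hickernell (1998). Tang, Xu and Lin (2012) expressed the average CD over all level permutations of a three-level design through its word-length pattern, and then searched the permutations for the smallest value. Zhou and Xu (2014) extended the formula to other discrepancies and numbers of levels. These formulas describe an average. Much less is known about the minimum, which is what defines a uniform design.

For unrestricted point sets the minimal squared discrepancy has order $N^{-2}(\log N)^{n-1}$. The lower bound is due to Roth (1954). Matching constructions were given by Davenport (1956), Roth (1980), Frolov (1980) and Chen and Skriganov (2002). Work on the leading constant, such as Hinrichs and Markhasin (2011) and Hinrichs and Larcher (2016), has had to treat the lower and upper limits separately. We know of no published proof that they agree.

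The known constructions also suggest that the criterion matters. For example, let $\eta=0.124455\ldots$. For the Fibonacci lattice, $N^2/\log N$ times the squared discrepancy tends to $\eta^2$ for the extreme discrepancy and to $3\eta^2$ for the star discrepancy. Symmetrization lowers the second value to $2\eta^2$; see Bilyk, Temlyakov and Yu (2012), Hinrichs, Kritzinger and Pillichshammer (2021) and Borda (2021).

Here we show that the limit exists for every number of factors, and that the apparent dependence on the criterion is a removable boundary effect. The argument first extracts an invariant point process from nearly optimal designs. It then cuts designs of every large size out of this process and repairs their boundaries. This plan resembles the screening method for Coulomb gases [Sandier and Serfaty (2015)].

The main difficulty is the repair when there are many factors. Each face of the cube carries an error as large as the whole discrepancy, and general rounding theorems, such as that of Aistleitner, Bilyk and Nikolov (2018), lose too many logarithms to remove it. We cancel it with switches planted in advance in thin slabs. The switches are higher-dimensional versions of the moves of Jacobson and Matthews (1996), and planting them is in the spirit of the absorbing method of Rödl, Ruciński and Szemerédi (2006).

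Section 2 gives the minimum and compares the criteria. Section 3 describes the construction and bounds the constant. Section 4 treats good lattice point designs, and Section 5 lists what remains open. All proofs are in the Appendix.

## 2. Minimum discrepancy of balanced designs

An $(N,s^n)$-design is an $N\times n$ matrix with entries $0,\ldots,s-1$. It is *balanced* if every level occurs $N/s$ times in every column. A balanced design with $s=N$ is a Latin hypercube. We place level $i$ at $(2i+1)/(2s)$, so that a design becomes a multiset $D$ of $N$ points in $[0,1]^n$.

For any such multiset let $\sigma$ be its counting measure minus $N$ times Lebesgue measure. A symmetric positive semidefinite kernel $K$ on $[0,1]^2$ defines the squared discrepancy
$$\phi_K(D)=\frac1{N^2}\iint\prod_{j=1}^nK(x_j,y_j)\,d\sigma(x)\,d\sigma(y).$$
Let $H^1$ be the space of absolutely continuous functions on $[0,1]$ with square-integrable derivative.

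**Definition 2.1.** The kernel $K$ is *admissible*, with *roughness* $\gamma>0$, if

1. $K(x,y)+\gamma|x-y|/2$ is a finite sum of products $f(x)g(y)$ with $f,g\in H^1$;
2. $K(x,y)-a\{\min(x,y)-xy\}$ is positive semidefinite for some $a>0$.

We write $\mu=\iint K(x,y)\,dx\,dy$.

Condition 2 says that the reproducing kernel Hilbert space of $K$ contains all $f\in H^1$ with $f(0)=f(1)=0$. The usual kernels are admissible; see Table 1. The mixture discrepancy is due to Zhou, Fang and Ning (2013).

**Table 1.** Admissible kernels, with $d=|x-y|$, $\tilde x=|x-\frac12|$ and $\tilde y=|y-\frac12|$

| Discrepancy | $K(x,y)$ | $\gamma$ | $\mu$ |
|---|---|---|---|
| Centered | $1+(\tilde x+\tilde y-d)/2$ | $1$ | $13/12$ |
| Wrap-around | $3/2-d+d^2$ | $2$ | $4/3$ |
| Mixture | $15/8-(\tilde x+\tilde y)/4-3d/4+d^2/2$ | $3/2$ | $19/12$ |
| Star | $1-\max(x,y)$ | $1$ | $1/3$ |
| Extreme | $\min(x,y)-xy$ | $1$ | $1/12$ |
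| Periodic | $1/2-d+d^2$ | $2$ | $1/3$ |

**Theorem 2.2.** *For every $n\ge2$ there is a constant $0<c_n<\infty$ such that the following hold for every admissible $K$.*

(a) *Over all multisets of $N$ points in $[0,1]^n$, as $N\to\infty$,*
$$\min_D\phi_K(D)=(1+o(1))\,\gamma^nc_n\frac{(\log N)^{n-1}}{N^2}.$$

(b) *Over all balanced $(N,s^n)$-designs, as $s\to\infty$ and uniformly over the multiples $N$ of $s$,*
$$\min_D\phi_K(D)=(1+o(1))\left\{\frac{n\gamma\mu^{n-1}}{12s^2}+\gamma^nc_n\frac{(\log N)^{n-1}}{N^2}\right\}.$$

The first term in (b) is the cost of having only $s$ levels, and the second is the cost of having only $N$ runs. Balanced designs are asymptotically as good as arbitrary point sets exactly when $N/s=o((\log N)^{(n-1)/2})$. In particular, the restriction to Latin hypercubes costs nothing to first order.

**Example 2.3.** Let $s=N$. All Latin hypercubes are level permutations of one another, and all have minimum aberration. The uniform minimum aberration designs of Tang, Xu and Lin (2012) are therefore the Latin hypercubes with the least CD. The average CD over level permutations has order $1/N$ [Fang, Ma and Winker (2002)]. By Theorem 2.2, the best permutation gives $(c_n+o(1))(\log N)^{n-1}/N^2$.

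Call a sequence of balanced designs with $s\to\infty$ *asymptotically uniform under $K$* if its discrepancy is $1+o(1)$ times the minimum in (b). The next result shows that one need not choose among the criteria.

**Theorem 2.4.** *A sequence that is asymptotically uniform under the CD is asymptotically uniform under every admissible kernel.*

## 3. Construction of asymptotically uniform designs

For an interval $I$ with left endpoint $l$, define the tent function
$$\tau_I(x)=\max\{0,\min(y,1-y)\},\qquad y=(x-l)/|I|.$$
For a box $B=\prod I_j$ put $\tau_B(x)=\prod\tau_{I_j}(x_j)$, so that $\int\tau_B=4^{-n}|B|$. All boxes have sides parallel to the axes. A point process is a random locally finite multiset $X$ in $\mathbb R^n$, and $X(f)$ denotes the sum of $f$ over its points.

**Definition 3.1.** A point process is *invariant* if its law is preserved by all translations and by all positive diagonal matrices of determinant one. In that case
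$$w(v)=E\{X(\tau_B)-4^{-n}v\}^2,\qquad |B|=v,$$
depends only on $v$. The *energy* of $X$ is
$$\mathcal E(X)=\frac1{(n-1)!\,(\log2)^n}\int_0^\infty w(v)\,\frac{dv}v.$$

**Theorem 3.2.** *The constant $c_n$ is the minimum of $\mathcal E(X)$ over all invariant point processes in $\mathbb R^n$.*

The proof converts any invariant process into designs, as follows.

1. Scale the process to intensity $N$ and keep its points in a box slightly smaller than the unit cube.
2. Fill the remaining shell with thin slabs, each holding $2^n$ translates of a digital net.
3. Use the translates as switches to cancel the errors on the faces of the inner box.
4. Sort each column and assign the levels in order.

Theorem 3.2 also gives explicit bounds.

**Theorem 3.3.** *Let $\mathbb F$ be a totally real number field of degree $n$, with discriminant $d_{\mathbb F}$, class number $h$, regulator $R$ and Dedekind zeta function $\zeta_{\mathbb F}$. Then*
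$$\frac1{2(9\log2)^n}\le(n-1)!\,c_n\le\frac{|\zeta_{\mathbb F}(-1)|}{2^{n-1}hR\sqrt{d_{\mathbb F}}}.$$

The upper bound uses the lattices of Frolov (1980). For $n=2$, zeta values appear in this role in Beck (2014), and the field $\mathbb Q(\sqrt5)$ gives the value $\eta^2$ mentioned in the Introduction. The lower bound on $\sqrt{c_n}$ exceeds the constant of Hinrichs and Markhasin (2011) by a factor of about $1.64\,(4/3)^n$. Table 2 uses the fields of smallest discriminant, all of which have $h=1$.

**Table 2.** Bounds on $\sqrt{c_n}$

| $n$ | $d_{\mathbb F}$ | $\zeta_{\mathbb F}(-1)$ | $R$ | Lower | Upper |
|---|---|---|---|---|---|
| 2 | 5 | $1/30$ | 0.48121 | 0.1133 | 0.1245 |
| 3 | 49 | $-1/21$ | 0.52545 | 0.0320 | 0.0403 |
| 4 | 725 | $2/15$ | 0.82507 | 0.0074 | 0.0112 |

## 4. Connection to good lattice point designs

The classical construction of uniform designs is the good lattice point method. With linear level permutations allowed, it produces the Latin hypercubes
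$$x_{ij}=ig_j+b_j\pmod N,\qquad \gcd(g_j,N)=1.$$
No choice of generator or shift makes these designs asymptotically uniform.

**Theorem 4.1.** *Every sequence of good lattice point designs with $N\to\infty$ satisfies*
$$\phi_{\rm CD}(D)\ge(n+1-o(1))\,c_n\frac{(\log N)^{n-1}}{N^2}.$$

The cyclic symmetry forces each of the $n$ directions to contribute a boundary error as large as the interior error. For $n=2$ the same factor 3 is visible in the exact star discrepancy formula quoted by Hinrichs, Kritzinger and Pillichshammer (2021).

## 5. Conclusion

For a fixed number of factors and many levels, the minimum discrepancy has an exact first-order asymptotic form. One constant per dimension serves for all the usual criteria, and minimizing the CD minimizes the others as well.

We have not evaluated $c_n$. It is natural to ask whether a number field attains it. Our error terms are not effective, so the construction is not a recipe for small run sizes, and the results do not cover a fixed number of levels. When $N$ is a higher power of $s$, the first term in Theorem 2.2(b) dominates, and the exact size of the next term remains open.

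## Appendix: Proofs of all theorems

Throughout, $n\ge2$ is fixed and $L=\log N$. We write $A\succeq B$ if $A-B$ is positive semidefinite. Such inequalities between positive semidefinite operators or kernels are preserved by tensor products.

Let $\omega$ be Lebesgue measure on $[0,1)$ plus a unit mass at $1$. Unmarked norms and inner products refer to $L^2(\omega)$ or $L^2(\omega^n)$. The *distribution function* of a signed measure $\sigma$ on $[0,1]^n$ is $\Delta(x)=\sigma([0,x])$.

Every $f\in H^1$ satisfies $f(x)=\langle1_{[x,1]},f^\sharp\rangle$, where $f^\sharp=-f'$ on $[0,1)$ and $f^\sharp(1)=f(1)$. Also $1-\max(x,y)=\langle1_{[x,1]},\Pi1_{[y,1]}\rangle$, where $\Pi$ is multiplication by $1_{[0,1)}$. So an admissible kernel has the form
$$K(x,y)=\langle1_{[x,1]},A1_{[y,1]}\rangle,\qquad A=\gamma\Pi+V,$$
with $V$ of finite rank. The indicators span a dense subspace, so $A$ is self-adjoint and $A\succeq0$. Moreover
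$$N^2\phi_K(D)=\langle\Delta,A^{\otimes n}\Delta\rangle=:\|\Delta\|_K^2 .$$
With $\iota(x)=x$ we have $\langle\iota,A\iota\rangle=\mu$. For the CD,
$$\langle f,Af\rangle=f(1)^2+\int_0^1\{f(x)-f(1)1_{[1/2,1]}(x)\}^2dx,\tag{A.1}$$
and $A$ is invertible.

Let $P_J$ be the orthogonal projection onto the functions that vanish at $1$ and have integral zero on each dyadic interval of length $2^{-J}$. Put $Q_J=I-P_J$. Then $P_J\to0$ strongly as $J\to\infty$. Condition 2 of Definition 2.1 reads $A\succeq aP_0$; in particular $\mu>0$.

**Lemma A.1.** *For each $\varepsilon>0$ and all large $J$, we have $A\succeq(1-\varepsilon)(\gamma P_J+Q_JAQ_J)$.*

*Proof.* Since $A\succeq aP_0$, the null space of $A$ lies in the range of $Q_J$. Since $A-\gamma I$ has finite rank, $A\succeq a'I$ on the orthogonal complement of its null space, for some $a'>0$.

Put $f_1=P_Jf$ and $f_2=Q_Jf$, and let $f_3$ be the component of $f_2$ orthogonal to the null space. Then $Af_2=Af_3$ and $\langle f_1,\Pi f_3\rangle=0$. With $\delta_J=\|P_JV\|\to0$, we get
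$$\langle f,Af\rangle\ge(\gamma-\delta_J)\|f_1\|^2-2\delta_J\|f_1\|\|f_3\|+\langle f_2,Af_2\rangle .$$
The claim follows because $a'\|f_3\|^2\le\langle f_2,Af_2\rangle$. ∎

Let $h_I$ equal $1$ on the left half of $I$ and $-1$ on the right half, with half-open halves. Let $h_B$ be the corresponding product for a box $B$. Since $\int_p^\infty h_I=-|I|\tau_I(p)$,
$$\int\Delta h_B=(-1)^n|B|\,\sigma(\tau_B).\tag{A.2}$$
Hence $\|P_J^{\otimes n}\Delta\|^2=\sum|B|\sigma(\tau_B)^2$, summed over dyadic boxes with all sides at most $2^{-J}$.

For real $\lambda>0$, let $M(\lambda)$ be the infimum of $\|P_0^{\otimes n}\Delta\|^2$ when $\sigma$ is the counting measure of any finite multiset in $[0,1]^n$ minus $\lambda$ times Lebesgue measure. Define
$$c=\liminf_{\lambda\to\infty}\frac{M(\lambda)}{(\log\lambda)^{n-1}}.$$
This is finite by Lemma A.4 below, and it will be the constant $c_n$. Rescaling each of the $2^{Jn}$ dyadic subcubes shows that, for fixed $J$ and every multiset of $N$ points,
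$$\|P_J^{\otimes n}\Delta\|^2\ge M(2^{-Jn}N)\ge(c-o(1))L^{n-1}.\tag{A.3}$$
Put $B_K=n\gamma\mu^{n-1}N^2/(12s^2)$.

**Lemma A.2.** *Every multiset of $N$ points has $\|\Delta\|_K^2\ge(\gamma^nc-o(1))L^{n-1}$ as $N\to\infty$. Every $(N,s^n)$-design with $N\ge s\to\infty$ has*
$$\|\Delta\|_K^2\ge(1-o(1))(B_K+\gamma^ncL^{n-1}).$$

*Proof.* Put $\eta_J=Q_JA\iota$. By the Cauchy–Schwarz inequality, $\langle f,Q_JAQ_Jf\rangle\ge\langle f,\eta_J\rangle^2/\mu$. Insert this in Lemma A.1, take the tensor power and keep $n+1$ of its terms:
$$\|\Delta\|_K^2\ge(1-\varepsilon)^n\Big\{\gamma^n\|P_J^{\otimes n}\Delta\|^2+\gamma\mu^{1-n}\sum_{j=1}^n\|P_JY_j\|^2\Big\},$$
where $Y_j(x_j)=\int\Delta(x)\prod_{i\ne j}\eta_J(x_i)\,d\omega(x_i)$. With (A.3) this proves the first claim.

For an $s$-level design, $Y_j$ is linear between consecutive levels, with slope $-N\langle\iota,\eta_J\rangle^{n-1}$. At least $s-1-2^J$ of these gaps lie inside a dyadic interval of length $2^{-J}$. On each of them $P_JY_j$ differs from $Y_j$ by a constant. Therefore
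$$\|P_JY_j\|^2\ge(s-1-2^J)\,\frac{N^2\langle\iota,\eta_J\rangle^{2n-2}}{12s^3}.$$
Since $\langle\iota,\eta_J\rangle\to\mu$, the second claim follows by letting $s\to\infty$, then $J\to\infty$, then $\varepsilon\to0$. ∎

**Lemma A.3.** *There is an invariant point process with $\mathcal E(X)\le c$.*

*Proof.* Take $\lambda\to\infty$ along a sequence, with multisets $\mathcal P_\lambda$ such that $\|P_0^{\otimes n}\Delta\|^2\le(c+o(1))(\log\lambda)^{n-1}$.

In coordinate $j$ consider the intervals $a_j+r_j2^{-\alpha}[i,i+1]$, with $\alpha\ge0$ and $i$ integers, that lie in $[0,1]$. Their Haar functions are orthogonal and have mean zero. By (A.2) and Bessel's inequality, $\sum|B|\sigma(\tau_B)^2\le\|P_0^{\otimes n}\Delta\|^2$ over their products. Average over $a_j$ uniform on $[0,r_j)$ and $\log r_j$ uniform on $[0,\log2)$. Writing $B(t,\ell)=\prod[t_j,t_j+\ell_j]$, we obtain
$$\iint_{B(t,\ell)\subset[0,1]^n}\sigma(\tau_{B(t,\ell)})^2\,\frac{dt\,d\ell}{\ell_1\cdots\ell_n}\le(\log2)^n\|P_0^{\otimes n}\Delta\|^2.\tag{A.4}$$

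Now let $t$ be uniform on $[0,1]^n$. Independently, let $y$ be uniform on the simplex $\{y_j\ge0,\ \sum y_j=\log\lambda\}$, and put $\ell_j=e^{-y_j}$. Let $X_\lambda$ be the image of $\mathcal P_\lambda$ under the map $p\mapsto((p_j-t_j)/\ell_j)_j$.

Let $B_v=[0,v]\times[0,1]^{n-1}$, and let $\mathcal G_v$ be the event that the preimage of $B_v$ lies in the unit cube. For fixed $v$, its probability tends to one. The density of $(y_2,\ldots,y_n)$ is $(n-1)!/(\log\lambda)^{n-1}$, so (A.4) gives
$$\int_0^\infty E\big[\{X_\lambda(\tau_{B_v})-4^{-n}v\}^2;\mathcal G_v\big]\frac{dv}v\le(n-1)!\,(\log2)^n(c+o(1)).\tag{A.5}$$

Next we check tightness. Since $\sigma(\tau_{[0,1]^n})^2\le\|P_0^{\otimes n}\Delta\|^2$, the multiset $\mathcal P_\lambda$ has $O_\varepsilon(\lambda)$ points in $[\varepsilon,1-\varepsilon]^n$. For a bounded Borel set $S$, the preimage of $S$ lies in this cube with probability at least $1-2n\varepsilon-o(1)$. The expectation of $X_\lambda(S)$ on that event is $O_\varepsilon(1)$. Thus $X_\lambda(S)$ is tight. By the standard compactness criterion [Kallenberg (2017), Chapter 4], a subsequence converges in law, in the vague topology, to a point process $X$.

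A fixed translation of $X_\lambda$ amounts to replacing $t_j$ by $t_j+a_j\ell_j$. A fixed positive diagonal map of determinant one amounts to adding to $y$ a fixed vector with sum zero. Either change alters the law of $(t,y)$ by $o(1)$ in total variation. Hence $X$ is invariant.

Finally, $\tau_{B_v}$ is continuous with compact support. Applying Fatou's lemma in (A.5), first to the expectation and then to the integral, gives $\mathcal E(X)\le c$. ∎

Fix a prime $b\ge n$. For every $m\ge1$, Faure (1982) constructed a digital $(0,m,n)$-net in base $b$. It has $b^m$ points, one in each $b$-adic box of volume $b^{-m}$. Let $\mathcal N$ be this net with a uniformly random digital shift. The following estimate is standard; see Dick and Pillichshammer (2010) for the Walsh analysis.

**Lemma A.4.** *If a box $B\subset[0,1]^n$ has at most $d\ge1$ sides different from $[0,1]$, then*
$$E\{\mathcal N(B)-b^m|B|\}^2=O(m^{d-1}),$$
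*uniformly in $B$. If $b^m|B|\ge(2b)^n$, then almost surely $\mathcal N(B)\ge(2b)^{-n}b^m|B|$.*

*Proof.* The mean square is $b^{2m}$ times the sum of the squared moduli of the Walsh coefficients of $1_B$ over the nonzero vectors of the dual net. Consider the frequencies whose $j$th entry has $a_j$ digits, and put $i=\sum a_j$. Their coefficients are $O(b^{-i})$, and vanish unless $a_j=0$ for every full side. The dual net contains none of these frequencies if $0<i\le m$, and at most $b^{i-m}$ if $i>m$. So the mean square is
$$O\Big(b^{2m}\sum_{i>m}i^{d-1}b^{-i-m}\Big)=O(m^{d-1}).$$
For the second claim, $B$ contains a $b$-adic box of volume at least $(2b)^{-n}|B|$. ∎

For $x\in[0,1]$ put $[x]=\lfloor sx+1/2\rfloor/s$. For an $(N,s^n)$-design write $\Delta=\Delta_0+\Delta_1$, where
$$\Delta_0(x)=N\Big(\prod_j[x_j]-\prod_jx_j\Big),\qquad\Delta_1(x)=\#\{\text{runs in }[0,x]\}-N\prod_j[x_j].$$
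The function $\Delta_1$ depends on $x$ only through $([x_j])_j$.

Let $\psi_s(x)=s([x]-x)$ between the first and the last level, and $\psi_s=0$ elsewhere. As $s\to\infty$,
$$\Delta_0=\frac Ns\Big\{\sum_j\psi_s(x_j)\prod_{i\ne j}x_i+o(1)\Big\}\quad\text{in }L^2(\omega^n).\tag{A.6}$$
We have $\|\psi_s\|^2\to1/12$ and $\psi_s\to0$ weakly, so $A\psi_s=\gamma\psi_s+o(1)$. Also $\psi_s$ has integral zero between consecutive levels, where $\Delta_1$ is constant. It follows that
$$\|\Delta\|_K^2=(1+o(1))B_K+\|\Delta_1\|_K^2+o(N/s)\|\Delta_1\|.\tag{A.7}$$

The next lemma is the main step.

**Lemma A.5.** *Let $X$ be an invariant process with finite energy $\mathcal E$. As $N\to\infty$, for the divisors $s\ge N/L^n$ of $N$, there are balanced $(N,s^n)$-designs such that $\|\Delta_1\|^2=O(L^{n-1})$ and, for every admissible $K$,*
$$\|\Delta_1\|_K^2\le(\gamma^n\mathcal E+o(1))L^{n-1}.$$

*Proof.* Fix $0<\theta<1/(2n)$. Constants $C$ depend only on $n$ and $X$. The symbols $O$ and $o$ may also depend on $\theta$, and are uniform in $s$.

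*Step 1: a Haar expansion.* By averaging over $\log\rho$, choose $\rho\in[1,2)$ with
$$\sum_{i\in\mathbb Z}w(\rho2^{-i})\le(n-1)!\,(\log2)^{n-1}\mathcal E.$$
Since $w$ is finite somewhere, the number of points of $X$ in any bounded box has a finite second moment. Cutting a box of volume $\rho$ into $2^i$ translates of a smaller box shows that $w(\rho2^{-i})\le C2^{-i}$ for $i\ge0$.

Choose $r\in[1/\theta,2/\theta)$ and an integer $k$ with $Nr^n=\rho2^k$. Then $k\log2=L+O(1)$. Let $\sigma$ be the counting measure of $N^{-1/n}X$ minus $N$ times Lebesgue measure. On $\Omega=[0,r]^n$ define
$$H(x)=\int_\Omega\prod_j\big(1\{p_j\le x_j\}-1+p_j/r\big)\,d\sigma(p).$$
The mixed difference of $H$ over a box $(a,a']\subset\Omega$ is $\sigma((a,a'])$. Also $H$ has mean zero in each variable. As in (A.2),
$$H=(-1)^n\sum_B\sigma(\tau_B)h_B\quad\text{in }L^2(\Omega),$$
summed over the dyadic boxes of $\Omega$.

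Say that $B$ has *shape* $\alpha$ if its sides are $r2^{-\alpha_j}$, and put $|\alpha|=\sum\alpha_j$. The boxes of shape $\alpha$ contribute $w(\rho2^{k-|\alpha|})$ to $r^{-n}E\int H^2$. Let $G$ be the sum of those terms for which
$$\min_j\alpha_j\ge\theta k,\qquad|\alpha|\le k+\theta k/2,\qquad|\sigma(\tau_B)|\le k.$$

There are $\binom{k+i+n-1}{n-1}$ shapes with $|\alpha|=k+i$. At most $n(\theta k+1)(k+i+1)^{n-2}$ of them violate the first condition. The series $\sum_i(1+\max(i,0))^{n-1}w(\rho2^{-i})$ converges. By dominated convergence, the other two conditions remove only $o(k^{n-1})$ from the mean square, and
$$r^{-n}E\int_\Omega G^2\le(\mathcal E+o(1))L^{n-1},\qquad r^{-n}E\int_\Omega(H-G)^2\le(C\theta+o(1))L^{n-1}.\tag{A.8}$$

Put $q=\lceil\theta k/(8n)\rceil$. For each shape $\alpha$ satisfying the first two conditions, let $\beta_j$ be the least multiple of $q$ exceeding $\alpha_j$. Grouping terms by $\beta$ gives $G=\sum_\beta G_\beta$, with only $O(1)$ groups. Each $G_\beta$ is constant on the dyadic cells of shape $\beta$. For large $N$,
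$$\sum_\beta|G_\beta|\le k^{n+2},\qquad\beta_j\ge\theta k,\qquad\sum_{j\in u}\beta_j\le(1-\theta/4)k\tag{A.9}$$
for every proper subset $u$ of $\{1,\ldots,n\}$. The last bound holds because omitting a coordinate lowers $|\alpha|$ by at least $\theta k$.

*Step 2: the inner box.* Put $\delta=N^{-\theta/(8n+16)}$, and choose $m$ with $\delta^2N/b<b^m\le\delta^2N$. A *face* $F$ consists of a proper subset $u$ of the coordinates, together with a choice of the lower or upper side for each $j\notin u$.

Take the pairs $(F,\beta)$ one at a time. For each, pick a coordinate $i\notin u$. From what remains of the unit cube, cut off a slab of volume $2^nb^m/N$ that is thin in coordinate $i$ and lies on the side chosen by $F$. There are $O(1)$ slabs, each of thickness $O(\delta^2)$. They leave a box
$$W=\prod_j(z_j^-,z_j^+],\qquad 0<z_j^-=O(\delta^2),\quad0<1-z_j^+=O(\delta^2).$$
Let $\chi_j$ be the indicator of $[z_j^-,z_j^+)$ and $\chi(x)=\prod\chi_j(x_j)$. For a given face and $j\notin u$, write $z_j$ for the chosen endpoint $z_j^\pm$.

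Let $t$ be uniform on $[0,r-1]^n$ and independent of $X$. Write $f^t(x)=f(x+t)$. Place in $W$ the points of $(N^{-1/n}X-t)\cap W$. Taking mixed differences, the distribution function of these points minus $N$ times Lebesgue measure on $W$ is
$$H^t\chi+\sum_F\pm\Phi_F[H],\qquad\Phi_F[f](x)=f^t(x_u,z)\prod_{j\in u}\chi_j(x_j)\prod_{j\notin u}1\{x_j\ge z_j\}.\tag{A.10}$$
The sign is $-1$ raised to the number of lower sides of $F$.

We measure errors in the norm $\|f\|_s=\|f([\cdot])\|$. This is the $L^2$ norm for the product of copies of the image of $\omega$ under $x\mapsto[x]$. The image measure has total mass 2, and gives an interval of length $l$ in $[0,1)$ mass at most $l+1/s$.

For fixed $x$, each term of (A.10) evaluates $H$ at a point that is uniform on a translate of $[0,r-1]^n$ inside $\Omega$. By (A.8), replacing $H$ by $G$ throughout (A.10) causes an error whose expected squared $\|\cdot\|_s$ norm is at most $(C\theta+o(1))L^{n-1}$.

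*Step 3: filling the slabs.* Let $S$ be the slab of $(F,\beta)$, thin in coordinate $i$. Put $\ell_j=r2^{-\beta_j}$ for $j\in u$, and $\ell_j=0$ otherwise. Map a randomly shifted net $\mathcal N$ affinely onto $S$. Fill $S$ with the $2^n$ translates
$$\mathcal N+(\epsilon_j\ell_j)_j,\qquad\epsilon\in\{0,1\}^n,$$
taken modulo the side lengths of $S$ and counted with multiplicity. This gives exactly $N|S|$ points.

Consider the distribution function at $x$ of these points minus $N$ times Lebesgue measure on $S$. It is zero if $x_i$ lies before the slab. A translated box splits modulo $S$ into at most $2^n$ boxes with the same full sides. So by Lemma A.4 the mean square is $O(L^{n-2})$ if $x_i$ lies beyond the slab. It is $O(L^{n-1})$ if $x_i$ lies inside the slab, which happens on a set of mass $O(\delta^2)$. Thus all slabs together contribute an error of expected squared $\|\cdot\|_s$ norm $O(L^{n-2})$.

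*Step 4: switching.* We use the slab $S$ to cancel the term $\pm\Phi_F[G_\beta]$. The function $G_\beta^t(\cdot,z)$ is constant on the cells $\prod_{j\in u}[l_j,l_j+\ell_j)$ of a grid. Call a cell *interior* if $[l_j,l_j+2\ell_j]\subset(z_j^-,z_j^+)$ for all $j\in u$. If $u$ is empty, there is one cell, and it is interior.

For an interior cell, let $\nu$ be an integer nearest to the value of $\mp G_\beta^t(\cdot,z)$ on it. Choose $|\nu|$ distinct points $p$ of the net in $S$ with
$$l_j\le p_j\le l_j+\delta\ell_j\quad(j\in u),\qquad|p_j-z_j|\le\delta\quad(j\notin u).$$
These conditions define a box that occupies at least a fraction $\delta^n2^{-(1-\theta/4)k}$ of $S$, by (A.9). In coordinate $i$ the condition is automatic. By Lemma A.4 this box contains at least a constant times $\delta^{n+2}N^{\theta/4}=N^{\theta/8}$ net points. Since $|\nu|\le k^{n+2}+1$, the choice is possible.

For each chosen $p$, change the multiplicity of the point $p+(\epsilon_j\ell_j)_j$ by
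$$\operatorname{sign}(\nu)\,(-1)^{\sum_{j\in u}\epsilon_j},\qquad\epsilon\in\{0,1\}^u,$$
where $\epsilon_j=0$ for $j\notin u$. All these points were placed in Step 3, without wrapping around. Different cells use different points $p$. Hence no multiplicity becomes negative. This switch adds to the distribution function the term
$$\operatorname{sign}(\nu)\prod_{j\in u}1\{p_j\le x_j<p_j+\ell_j\}\prod_{j\notin u}1\{x_j\ge p_j\}.$$

The sum of these terms cancels $\pm\Phi_F[G_\beta]$ to within $1/2$, except when some coordinate $x_j<1$ satisfies one of the following:

- $j\in u$, and $x_j$ is within $\delta\ell_j$ of a cell boundary or within $3\ell_j$ of $z_j^\pm$;
- $j\notin u$, and $x_j$ is within $\delta$ of $z_j$.

For $j\in u$, (A.9) gives $\ell_j=O(N^{-\theta})$ and $1/(s\ell_j)=O(L^nN^{-\theta/4})$. So the exceptional set has mass $O(\delta)$. On it the error is $O(k^{n+2})$, because each $x$ is affected by switches from at most $2^n$ cells. The squared $\|\cdot\|_s$ norm of the error is therefore $O(1)$.

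Do this for all pairs $(F,\beta)$. We obtain a multiset $\mathcal P$ in the unit cube. Let $\Delta_{\mathcal P}$ be the distribution function of $\mathcal P$ minus $N$ times Lebesgue measure. Steps 2–4 show that
$$Z=\|\Delta_{\mathcal P}-G^t\chi\|_s\quad\text{satisfies}\quad EZ^2\le(C\theta+o(1))L^{n-1}.\tag{A.11}$$

*Step 5: balancing.* The function $G^t\chi$ vanishes whenever a coordinate equals $1$. Evaluating at $(1,\ldots,1)$ gives $|\#\mathcal P-N|\le Z$. Add or delete points to make $\#\mathcal P=N$. This changes $\Delta_{\mathcal P}$ by at most $Z$ at each point. The marginals $\Delta^{(j)}(x_j)=\Delta_{\mathcal P}(1,\ldots,x_j,\ldots,1)$ then have $\|\cdot\|_s$ norm at most $CZ$.

In each column, sort the runs and give the first $N/s$ of them level $0$, the next $N/s$ level $1$, and so on. Suppose that every $x_j$ is a multiple of $1/s$. The runs with level below $sx_j$ and the runs with $p_j\le x_j$ are both initial segments of the sorted order. Their sizes differ by $|\Delta^{(j)}(x_j)|$. So the resulting balanced design satisfies
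$$|\Delta_1(x)-\Delta_{\mathcal P}(x)|\le\sum_j|\Delta^{(j)}(x_j)|.\tag{A.12}$$
Hence $\|\Delta_1-G^t\chi\|_s\le CZ$.

*Step 6: evaluating the discrepancy.* Take the dyadic cubes of $\Omega$ with side $r2^{-\lceil\theta k\rceil}$, translated by $-t$. Let $g=G^t$ on those contained in $W$, and $g=0$ elsewhere. By (A.9), $g$ agrees with $(G^t\chi)([\cdot])$ outside a set of $\omega^n$-measure $O(\delta)$, and both are bounded by $k^{n+2}$. Therefore
$$\|\Delta_1-g\|\le CZ+o(1).$$

By (A.8), $E\|g\|^2\le\{(1-\theta)^{-n}\mathcal E+o(1)\}L^{n-1}$. Together with (A.11), this shows that some realization has
$$\|g\|^2+\theta^{-1/2}Z^2\le(\mathcal E+C\theta^{1/2}+o(1))L^{n-1}.$$

In each variable, $g$ vanishes at $1$ and has integral zero on every interval of a partition of $[0,1)$ with mesh $O(N^{-\theta})$. So applying a fixed finite-rank operator in any one variable to $g$ gives a function of norm $o(\|g\|)$. Since $A=\gamma\Pi+V$, it follows that
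$$\|g\|_K^2=(\gamma^n+o(1))\|g\|^2.$$
Letting $\theta\to0$ slowly enough, so that the mesh also tends to zero, completes the proof. ∎

**Proof of Theorem 3.3, with $c_n$ replaced by $\inf_X\mathcal E(X)$.** The next proof shows that this infimum equals $c_n$.

Let $X$ have finite energy. Then it has a finite intensity $\lambda$, and $w(v)\ge(\lambda-1)^216^{-n}v^2$ forces $\lambda=1$. Since $\tau_B\ge0$ and multiplicities are integers,
$$EX(\tau_B)^2\ge EX(\tau_B^2)=12^{-n}v.$$
Thus $w(v)\ge12^{-n}v-16^{-n}v^2$. Integrating over $0<v<(4/3)^n$ gives $\int w(v)\,dv/v\ge9^{-n}/2$, which is the lower bound.

For the upper bound, embed a nonzero ideal $\mathfrak a$ of $\mathbb F$ in $\mathbb R^n$ and scale it to covolume one. Call this lattice $\Lambda^*$, and let $\Lambda$ be its dual. The group $U$ of squares of units preserves both lattices. Its logarithms form a lattice in $\{\sum y_j=0\}$, with covolume $2^{n-1}R$ in the coordinates $y_2,\ldots,y_n$.

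Let $y$ be uniform modulo this lattice, and let $X$ be a uniformly random translate of $\operatorname{diag}(e^{y_j})\Lambda$. This process is invariant. Parseval's identity and unfolding of the action of $U$ give
$$\int_0^\infty w(v)\frac{dv}v=\frac1{2^{n-1}R}\sum_{\xi\in(\Lambda^*\setminus0)/U}\ \prod_{j=1}^n\int_0^\infty|\widehat\tau_{[0,l]}(\xi_j)|^2\frac{dl}l .$$
We have $|\widehat\tau_{[0,l]}(\xi)|^2=\sin^4(\pi l\xi/2)/(\pi^4l^2\xi^4)$ and $\int_0^\infty a^{-3}\sin^4a\,da=\log2$. So the $j$th integral equals $\log2/(4\pi^2\xi_j^2)$.

Each integral ideal $\mathfrak b$ in the class of $\mathfrak a^{-1}$ corresponds to $2^n$ orbits of $U$, on which $\prod|\xi_j|=\operatorname{Norm}(\mathfrak b)/\sqrt{d_{\mathbb F}}$. Averaging over the $h$ classes shows that one of them has
$$\mathcal E(X)\le\frac{2d_{\mathbb F}\,\zeta_{\mathbb F}(2)}{(n-1)!\,(4\pi^2)^nhR}.$$
The functional equation $\zeta_{\mathbb F}(2)=(2\pi^2)^nd_{\mathbb F}^{-3/2}|\zeta_{\mathbb F}(-1)|$ turns this into the stated bound. ∎

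**Proof of Theorems 2.2 and 3.2.** Put $c_n=c$. By Lemma A.3 and the lower bound just proved, $c_n>0$. Lemma A.2 gives the lower bounds in both parts of Theorem 2.2.

For the upper bound in (b), first suppose that $s\ge N/L^n$. Apply Lemma A.5 to the process of Lemma A.3 and use (A.7).

If $s<N/L^n$, start instead from an $N$-point Hammersley set. Its distribution function satisfies $\sup|\Delta_{\mathcal P}|=O(L^{n-1})$ [Halton (1960)]. Assign levels as in Step 5. By (A.12), $\|\Delta_1\|=O(L^{n-1})=o(N/s)$, and (A.7) again gives the bound.

The case $s=N$ of (b) gives the upper bound in (a).

Finally, apply Lemma A.5 with $s=N$ to any invariant process of finite energy. Comparing with Lemma A.2 through (A.7) gives $c_n\le\mathcal E(X)$. By Lemma A.3, equality is attained. ∎

**Proof of Theorem 2.4.** Put $T=N^2/s^2+L^{n-1}$ and $\mathbf P=P_J^{\otimes n}$. Below, $\varepsilon_J$ denotes quantities that tend to zero as $J\to\infty$. All estimates hold for fixed $J$ and sufficiently large $s$.

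The operator $A$ of the CD is invertible. So (A.7) and asymptotic uniformity give
$$\|\Delta_1\|^2=O(T),\qquad\|\Delta_1\|_{\rm CD}^2\le c_nL^{n-1}+o(T).$$
Since $n\ge2$ and $P_J\iota\to0$, (A.6) gives $\|\mathbf P\Delta_0\|^2\le\varepsilon_JT$. Then (A.3) yields
$$\|\mathbf P\Delta_1\|^2\ge c_nL^{n-1}-\varepsilon_JT.$$

Choose $a\in(0,1]$ with $A\succeq aI$. By Lemma A.1,
$$A^{\otimes n}\succeq(1-\varepsilon_J)\{\mathbf P+a^n(I-\mathbf P)\}.$$
Comparing these bounds, we find
$$\|(I-\mathbf P)\Delta_1\|^2\le\varepsilon_JT,\qquad\|\mathbf P\Delta_1\|^2\le c_nL^{n-1}+\varepsilon_JT.$$

Let $K$ be any admissible kernel, with operator $A'$ and roughness $\gamma$. Then $\|A'P_J-\gamma P_J\|\to0$. Hence $\|\Delta_1\|_K^2\le\gamma^nc_nL^{n-1}+o(T)$. The conclusion follows from (A.7) and Theorem 2.2(b). ∎

**Proof of Theorem 4.1.** Define
$$K_J(x,y)=\sum_{|\kappa|>J}\frac{e^{2\pi i\kappa(x-y)}}{4\pi^2\kappa^2}.$$
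Then $K_0=(1/6-d+d^2)/2$ with $d=|x-y|$. So every $K_J$ satisfies condition 1 of Definition 2.1 with $\gamma=1$.

Let $\nu$ be a signed measure on $[0,1]$ with distribution function $f$. The function $f-f(1)1_{[1/2,1]}$ has mean $\int(1/2-x)\,d\nu$. For $\kappa\ne0$, its Fourier coefficient is $\widehat\nu(\kappa)/(2\pi i\kappa)+O(|f(1)|/|\kappa|)$. Fix $0<\varepsilon<1/2$. By (A.1) and Parseval's identity, for large $J$,
$$K_{\rm CD}(x,y)\succeq(x-\tfrac12)(y-\tfrac12)+(1-\varepsilon)K_J(x,y).\tag{A.13}$$
Here the term $f(1)^2$ in (A.1) absorbs the error, which is $O(f(1)^2/(\varepsilon J))$.

Let $\Psi$ be a Hilbert space feature map for the product of $n-1$ copies of $K_J$; it satisfies $\|\Psi\|\le1$. Let $S(y)=1/2-\{y\}$, where $\{y\}$ is the fractional part. Define
$$Y_j(z)=\Big\|\sum_{p\in D}S(z-p_j)\,\Psi\big((p_i)_{i\ne j}\big)\Big\|^2.$$
Note that $S(-p_j)=p_j-1/2$, and that $K_J$ has integral zero in each variable. The tensor power of (A.13) therefore gives
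$$N^2\phi_{\rm CD}\ge(1-\varepsilon)^n\Big\{N^2\phi_{K_J}+\sum_jY_j(0)\Big\}.\tag{A.14}$$

Since $\int_0^1S(z-x)S(z-y)\,dz=K_0(x,y)$ and $K_0\succeq K_J$, we have $\int_0^1Y_j\ge N^2\phi_{K_J}$. The design is invariant under a translation modulo one whose $j$th coordinate is $1/N$. So $Y_j$ has period $1/N$. For $0\le z\le1/N$ we have $\sum_p|S(z-p_j)-S(-p_j)|\le2$. It follows that
$$Y_j(0)^{1/2}\ge(N^2\phi_{K_J})^{1/2}-2.\tag{A.15}$$

We may assume that $N^2\phi_{\rm CD}\le(n+1)c_nL^{n-1}$. The kernel $K'=K_J+\varepsilon K_{\rm CD}$ is admissible with roughness $1+\varepsilon$. By Theorem 2.2(a), $N^2\phi_{K'}\ge(c_n-o(1))L^{n-1}$.

By (A.13), $K_J\preceq2K_{\rm CD}$. Expanding the tensor power of $K'$ then gives $\phi_{K'}\le\phi_{K_J}+C\varepsilon\phi_{\rm CD}$, with $C$ depending only on $n$. Hence
$$N^2\phi_{K_J}\ge\{1-C(n+1)\varepsilon-o(1)\}\,c_nL^{n-1}.$$
Insert this in (A.15) and (A.14), and let $\varepsilon\to0$. ∎
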